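\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}

\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newenvironment{named}[1]{\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{Rips' construction inside cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $Q$ be a finitely presented group and let $G$ be a noncompact simple Lie group of large enough dimension. We prove that every cocompact lattice in $G$ contains an undistorted hyperbolic subgroup which maps onto a finite index subgroup of $Q$ with finitely generated kernel. Consequently, with the exception of finitely many simple Lie groups, all cocompact lattices are noncoherent and have unsolvable membership problem. No assumption is made on Betti numbers or on the arithmetic type of the lattice. The proof builds on ideas of E.~Rips and L.~Bowen.
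\end{abstract}

\tableofcontents

\section{Introduction}

One says that a group is {\it coherent} when finite generation implies finite presentability for all of its subgroups. Lattices in ${\rm PSL}_2(\R)$ and ${\rm PSL}_2(\C)$ have this property~\cite{scott}. Its failure is only the mildest of the pathologies that finitely generated subgroups can display. Rips~\cite{rips} showed that any finitely presented group $Q$ is the quotient of a hyperbolic group by a {\it finitely generated} normal subgroup, so that the subgroups of a hyperbolic group can be as complicated as those of $Q$. For instance, there may be no algorithm deciding membership in a fixed finitely generated subgroup. See~\cite{wise,hw} for variations on this construction, and~\cite{jw,fls} for the coherence of Coxeter groups.

Kapovich~\cite{kapovich} conjectured that, apart from the two exceptions above, lattices in semisimple Lie groups are never coherent. Among other cases, he established the following:
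\begin{center}
{\it A cocompact lattice in ${\rm PU}(2,1)$ with positive virtual first Betti number is noncoherent.}
\end{center}
Py~\cite{py} extended this to the K\"ahler groups obtained by filling the cusps of nonuniform lattices, again under an assumption on the first Betti number. The arguments of~\cite{kapovich,py} start from a homomorphism to an Abelian group or from a totally geodesic subspace. The known lattices with unsolvable membership problem also have special features. Either they contain a product of two non-Abelian free groups~\cite{mihailova}, or, by an observation usually attributed to Agol, they contain a suitable reflection group for arithmetic reasons.

Many lattices offer no such starting point. Typical examples are the cocompact lattices in ${\rm PU}(p-1,1)$ and in ${\rm SL}_p(\R)$ built from a division algebra of odd prime degree $p$. For the former, the first Betti number of congruence subgroups vanishes~\cite{clozel}. The general constructions of subgroups in the literature, which apply regardless of such features, produce free groups~\cite{bowen} and surface groups~\cite{km,hamenstadt,klm}, and these are coherent. In this article we show that in large dimension Rips' construction can be carried out inside {\it every} cocompact lattice.

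\begin{defi}
Let $\Gamma$ be a finitely generated group and $Q$ a finitely presented group. A {\it Rips subgroup of $\Gamma$ over $Q$} is an undistorted subgroup $\Delta<\Gamma$ such that:
\begin{enumerate}
\item $\Delta$ is word-hyperbolic and is the fundamental group of a finite aspherical $2$-complex,
\item there is a homomorphism $\Delta\to Q$ with finitely generated kernel, whose image has finite index.
\end{enumerate}
\end{defi}

\begin{named}{Main Theorem}
For every finitely presented group $Q$ there is an integer $d(Q)$ with the following property. Let $G$ be a connected noncompact simple Lie group with trivial center, of dimension at least $d(Q)$. Then every cocompact lattice $\Gamma<G$ contains a Rips subgroup over $Q$.
\end{named}

When $G$ has rank one, a Rips subgroup is convex cocompact. Applying the theorem to Higman's universal group gives a bound which no longer depends on $Q$.

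\begin{named}{Corollary}
There is an integer $d$ such that every cocompact lattice $\Gamma$ in a connected noncompact simple Lie group with trivial center, of dimension at least $d$, has the following properties.
\begin{enumerate}
\item Every finitely generated recursively presented group is the quotient of a finitely generated subgroup of $\Gamma$ by a finitely generated normal subgroup.
\item The group $\Gamma$ is not coherent, and it contains two finitely generated subgroups whose intersection is not finitely generated.
\item The group $\Gamma$ has a finitely generated subgroup $N$ for which the membership problem is unsolvable. The distortion of $N$ is not bounded by any computable function, and $N$ is not separable in $\Gamma$.
\end{enumerate}
\end{named}

In particular the corollary applies to the fundamental group of every closed real or complex hyperbolic manifold of large dimension, and it gives Kapovich's conjecture for cocompact lattices in all but finitely many simple Lie groups. Our bound on the dimension is very large. We prove nothing about groups of small dimension or about nonuniform lattices, such as ${\rm SL}_3(\Z)$.

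The closest earlier work is that of Bowen~\cite{bowen}, who perturbs a free subgroup of $G$ into $\Gamma$ by building a finite model of its action on $\Gamma\backslash G$. Gluing almost closed pieces chosen according to Haar measure is also at the heart of the work of Kahn and Markovic~\cite{km}. A Rips subgroup, however, has many more relations than generators, and the resulting gluing equations are heavily overdetermined. We use two new ingredients. The first is a way of closing up a large polygon around a prescribed edge so that the other edges stay under control, with a loss that does not depend on the dimension. The second is the remark that in Rips' construction each generator {\it needs} only a few relations, while it can {\it carry} many more. This turns the gluing equations into inequalities.

The plan is as follows. Section~\ref{s:reflection} introduces the reflection group that we perturb and gives a criterion for embedding its subgroups into $\Gamma$. Section~\ref{s:polygons} contains the only analytic step, the construction of polygons. In Section~\ref{s:rips} we assemble these polygons and prove the theorem and its corollary.

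\section{Reflection groups and their perturbations}\label{s:reflection}

The material of this section is classical in spirit. We refer to~\cite{davis} for the facts on Coxeter groups that we use.

Let $S$ and $T$ be disjoint finite sets, of cardinalities $k\ge 3$ and $l\ge 3$, and let $m\ge 16$ be an even integer such that
\begin{equation}\label{e:angle}
\sin^2(\pi/m)<2/k.
\end{equation}
We consider the Coxeter group
$$\Lambda=\langle\, S\sqcup T \mid a^2=1 \ (a\in S\sqcup T),\ \ (st)^m=1\ (s\in S,\ t\in T)\,\rangle .$$
No two generators commute, and among any three generators two generate an infinite dihedral group. Hence $\Lambda$ is word-hyperbolic, by Moussong's criterion.

For $\kappa>1$, define a symmetric bilinear form on $\R^{S\sqcup T}$ by setting $\langle e_a,e_a\rangle=1$, $\langle e_s,e_t\rangle=-\cos(\pi/m)$ for $s\in S$ and $t\in T$, and $\langle e_a,e_b\rangle=-\kappa$ for distinct $a,b$ lying both in $S$ or both in $T$. This form is positive definite on the vectors whose coordinates sum to zero both on $S$ and on $T$. The orthogonal complement of this subspace is spanned by $k^{-1/2}\sum_{S}e_s$ and $l^{-1/2}\sum_T e_t$. As $\kappa\to 1$, the Gram determinant of these two vectors tends to
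$$(k-2)(l-2)-kl\cos^2(\pi/m),$$
which is negative by~\eqref{e:angle}. So for $\kappa$ close to $1$ the signature is $(n,1)$, with $n=k+l-1$. By~\cite{vinberg}, the $e_a$ are the normals of a polyhedron of the real hyperbolic space $\HH^n$, and the reflections in its facets generate a discrete copy of $\Lambda$ in ${\rm Isom}(\HH^n)$. A word-hyperbolic reflection group whose polyhedron has no pair of asymptotic facets is convex cocompact~\cite{dh}. This applies to $\Lambda$. Thus reduced words in $\Lambda$ trace uniform quasigeodesics in $\HH^n$.

Now let $\g$ be a noncompact simple real Lie algebra. If its dimension is large enough in terms of $n$, it is classical, and one of the standard inclusions
\begin{align*}
&{\rm O}(n,1)\subset {\rm O}(p,q)\subset {\rm U}(p,q)\subset {\rm Sp}(p,q),\qquad {\rm O}(n,1)\subset {\rm U}(p,q)\subset {\rm SO}^*(2p+2q),\\
&{\rm O}(n,1)\subset {\rm GL}_p(\R)\subset {\rm GL}_p(\C)\subset {\rm GL}_p(\mathbf{H}),\qquad {\rm O}(n,1)\subset {\rm O}_p(\C),\\
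&{\rm O}(n,1)\subset {\rm GL}_p(\R)\subset {\rm Sp}_{2p}(\R)\subset {\rm Sp}_{2p}(\C)
\end{align*}
gives an injective homomorphism ${\rm Isom}(\HH^n)\to{\rm Aut}(\g)$. In each case $\g\otimes\C$ embeds, as a representation of ${\rm Isom}(\HH^n)$, into a sum of copies of $(\C^{n+1})^{\otimes j}$ with $j\le 2$. We obtain a faithful representation $\rho:\Lambda\to{\rm Aut}(\g)$ with the following property, where $\zeta=\exp(2\pi\sqrt{-1}/m)$:
\begin{equation}\label{e:eigen}
\text{for $s\in S$ and $t\in T$, the eigenvalues of $\rho(st)$ on $\g\otimes\C$ lie in $\{\zeta^{j},\ |j|\le 2\}$.}
\end{equation}
The adjoint group has finite index in ${\rm Aut}(\g)$, so from now on we take $G={\rm Aut}(\g)$. We write $B_\varepsilon$ for the ball of radius $\varepsilon$ around the identity, for some left-invariant Riemannian metric.

The next proposition expresses the stability of convex cocompact groups. Compare~\cite[Theorem 1.3]{bowen} in rank one and~\cite{bps} in general. We include a proof.

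\begin{prop}\label{p:stable}
There exist $\varepsilon_0>0$, an integer $p_0$ and a linear representation of $G$ on a Euclidean space such that the following holds. If $a_1\cdots a_p$ is a nonempty reduced word and $g_i\in\rho(a_i)B_{\varepsilon_0}$, then $g_1\cdots g_p\neq 1$, and $\|g_1\cdots g_p\|\ge 2^{\lfloor p/p_0\rfloor}$ when $p\ge p_0$.
\end{prop}
{\it Proof.} Fix $o\in\HH^n$, with stabilizer $K$. Let $\exp(rY)$ be a one-parameter group of translations along a geodesic through $o$, with endpoints $\xi^{\pm}$. Let $V$ be the exterior power of $\g$ whose degree is the dimension of the top eigenspace of $Y$. Give $V$ a $K$-invariant scalar product for which $Y$ is symmetric. The top eigenvalue $\alpha>0$ of $Y$ on $V$ is simple, and we let $v$ be a unit eigenvector. An isometry $h=k_1\exp(rY)k_2$, with $k_1,k_2\in K$ and $r=d(o,ho)$, acts on $V$ by
\begin{equation}\label{e:block}
x\mapsto e^{\alpha r}\big(\langle u',x\rangle u+Ex\big),\qquad u=k_1v,\quad u'=k_2^{-1}v,
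\end{equation}
where $\|E\|\to 0$ as $r\to\infty$. By the Bruhat decomposition, $\langle v,k_1v\rangle\neq0$ whenever $k_1\in K$ satisfies $k_1\xi^+\neq\xi^-$.

Cut a reduced word of length $p\ge p_0$ into $\lfloor p/p_0\rfloor$ blocks, of lengths between $p_0$ and $2p_0$. If $h_1,h_2$ are consecutive blocks, the segment $[h_1^{-1}o,h_2o]$ passes within a bounded distance of $o$. So for large $p_0$ the angle at $o$ between $h_1^{-1}o$ and $h_2o$ is bounded below. Hence the corresponding vectors satisfy $|\langle u_1',u_2\rangle|\ge c$, for a constant $c\in(0,1]$ independent of $p_0$. Choose $p_0$ so large that every block has $\|E\|\le c^2/40$ and $e^{\alpha r}\ge 8/c$. Then choose $\varepsilon_0$ so small that the perturbed blocks still have the form~\eqref{e:block}, with $\|E\|\le c^2/20$.

If $x$ is a unit vector with $|\langle u',x\rangle|\ge c/2$, its image under a perturbed block has norm at least $2$. The direction of this image is within $c/5$ of $\pm u$, so it satisfies the same condition for the block immediately to the left. Induction gives the bound on the norm. The finitely many words of length less than $p_0$ are handled by decreasing $\varepsilon_0$, since $\rho$ is faithful.\hfill$\Box$

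\medskip
We will describe subgroups of $\Lambda$ by finite graphs.

\begin{defi}
A {\it $\Lambda$-graph} is a finite graph $\Omega$ without loops, whose edges are colored by $S\sqcup T$, such that:
\begin{enumerate}
\item each vertex $\omega$ lies on at most one edge of each color $a$, whose other end is then denoted by $\omega a$;
\item for $s\in S$ and $t\in T$, each component of the subgraph formed by the edges of colors $s$ and $t$ is either a cycle of length $2m$, called a {\it polygon}, or a path of length less than $m$.
\end{enumerate}
We denote by $K(\Omega)$ the complex obtained by attaching a disc to each polygon.
\end{defi}

\begin{prop}\label{p:graph}
Let $\Omega$ be a connected $\Lambda$-graph. Every edge path is homotopic in $K(\Omega)$, relative to its endpoints, to a path whose colors form a reduced word. The complex $K(\Omega)$ is aspherical, and $\pi_1(K(\Omega))$ embeds into $\Lambda$ as a quasiconvex subgroup.
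\end{prop}
{\it Proof.} By Tits' solution of the word problem, any word can be made reduced by deleting subwords $aa$ and by exchanging the two alternating words of length $m$ in $s$ and $t$. Along a path, a subword $aa$ is a backtrack, and an alternating subword of length $m$ is half of a polygon. So both moves are homotopies, which proves the first claim. It follows that the $1$-skeleton of the universal cover of $K(\Omega)$ embeds isometrically into the Cayley graph of $\Lambda$. This gives the last claim. The universal cover is then a simply connected subcomplex of the Davis complex. As the Davis complex is contractible of dimension $2$, this subcomplex has trivial $H_2$ and is contractible.\hfill$\Box$

\medskip
Let $\Gamma<G$ be a cocompact lattice. The group $G$ acts on the right on $X=\Gamma\backslash G$, preserving a probability measure $\mu$. An {\it $\varepsilon$-marking} of a $\Lambda$-graph is a map $f$ from its vertices to $X$ such that $f(\omega a)\in f(\omega)\rho(a)B_\varepsilon$ whenever $\omega a$ is defined.

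\begin{prop}\label{p:marking}
There is $\varepsilon>0$ such that, for every connected $\Lambda$-graph $\Omega$ admitting an $\varepsilon$-marking, $\pi_1(K(\Omega))$ is isomorphic to an undistorted subgroup of $\Gamma$.
\end{prop}
{\it Proof.} For each oriented edge from $\omega$ to $\omega a$, choose $g\in\rho(a)B_\varepsilon$ with $f(\omega)g=f(\omega a)$. The product of these elements along a backtrack or around a polygon is close to the identity and fixes a point of $X$. Since $X$ is compact, this product is trivial if $\varepsilon$ is small enough. Taking products along loops therefore defines a homomorphism from $\pi_1(K(\Omega),\omega_0)$ to the stabilizer of $f(\omega_0)$, which is a conjugate of $\Gamma$. If moreover $\varepsilon\le\varepsilon_0$, Propositions~\ref{p:stable} and~\ref{p:graph} show that this homomorphism is injective and is a quasi-isometric embedding.\hfill$\Box$

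\section{Closing up polygons in $\Gamma\backslash G$}\label{s:polygons}

By an {\it $S$-set} we mean a finite set on which each $s\in S$ acts, on the right, as an involution without fixed points. For $s\in S$, an {\it $s$-cycle} in an $S$-set is a sequence of ordered pairs $e_i=(y_i,y_i')$, indexed by $i\in\Z/m\Z$, such that $y_{i+1}=y_i's$. The pairs $e_i$ are meant to become the edges of color $t$ of a polygon. The next proposition says that such a cycle can be completed around any admissible pair, without overusing any other pair. It is essential that the constant $16$ depends neither on $m$ nor on $G$.

\begin{prop}\label{p:cycles}
Let $\varepsilon>0$. There exist an $S$-set $Z_0$, a map $f:Z_0\to X$ and symmetric functions $w_t:Z_0\times Z_0\to[0,\infty)$, for $t\in T$, with the following properties.
\begin{enumerate}
\item One has $f(ys)\in f(y)\rho(s)B_\varepsilon$ for all $y$ and $s$, and $f(y')\in f(y)\rho(t)B_\varepsilon$ whenever $w_t(y,y')>0$.
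\item For every $y$ and $t$, one has $1/2\le\sum_{y'}w_t(y,y')\le 2$.
\item For every $s$, $t$ and every pair $e$ with $w_t(e)>0$, there is a probability measure $P_{s,t}(\,\cdot\mid e)$ on the $s$-cycles with $e_0=e$, such that for every index $i$ and every pair $e'$,
$$\sum_{e}w_t(e)\,P_{s,t}(e_i=e'\mid e)\le 16\,w_t(e').$$
\end{enumerate}
\end{prop}
{\it Proof.} We use two small parameters $\tau$ and $\delta$. We write $o(1)$ for a quantity that becomes uniformly as small as we wish when $\tau$ is chosen small, and then $\delta$ is chosen small in terms of $\tau$.

\medskip
{\it The set $Z_0$.} Here we follow Bowen~\cite{bowen}. Partition $X$ into finitely many Borel cells $P$ of positive measure and of diameter at most $\delta$. The numbers $a_P=\mu(P)$ and $a^s_{PP'}=\mu(P\cap P'\rho(s))$ satisfy
$$a^s_{PP'}=a^s_{P'P},\qquad \sum_{P'}a^s_{PP'}=a_P .$$
Approximate them by a nonnegative rational solution having the same zeros, and rescale it so that all entries are even integers. Take $a_P$ points for each cell $P$, and let $f$ send them into $P$. Let $s$ exchange $a^s_{PP'}$ of the points of $P$ with as many points of $P'$, pairing them among themselves when $P=P'$. This defines $Z_0$. Each cell $P$ carries $(1+o(1))\mu(P)|Z_0|$ points, and $f(ys)$ is within a bounded multiple of $\delta$ from $f(y)\rho(s)$.

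\medskip
{\it A Gaussian sequence.} Fix $t\in T$ and a $\rho(t)$-invariant scalar product on $\g$. Let $\gamma$ be the standard Gaussian density on $\g$. Consider the vector space
$$\mathcal{B}=\Big\{(\beta_i)\in\g^{\Z/m\Z}\ :\ \sum_i\zeta^{ij}\beta_i=0\ \text{ for } |j|\le2\Big\}.$$
By~\eqref{e:eigen}, for every $s\in S$ and every $\beta\in\mathcal{B}$,
\begin{equation}\label{e:closed}
\sum_i\rho(st)^i\beta_i=0 .
\end{equation}
Let $\beta$ be the orthogonal projection to $\mathcal{B}$ of a standard Gaussian vector of $\g^{\Z/m\Z}$, multiplied by $\sqrt{m/(m-5)}$. Each $\beta_i$ has density $\gamma$. For $i\neq0$ the covariance of $\beta_i$ and $\beta_0$ is $r_i\,{\rm Id}$, where
$$r_i=-\frac{1}{m-5}\sum_{|j|\le2}\zeta^{ij},\qquad |r_i|\le\frac12 .$$
The vectors $\beta_i-r_i\beta_0$ are jointly independent of $\beta_0$. Choose $R$ so large that $|\beta_0|\le R$ with probability at least $0.9$, and so that with probability at least $1/2$ one has $|\beta_i-r_i\beta_0|\le R/8$ for all $i\neq 0$. Let $\mathcal{E}$ be the event that the latter inequalities hold and that $|\beta_0|\le 3R/2$. On $\mathcal{E}$ we have $|\beta_i|\le 7R/8$ for all $i\ne0$.

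\medskip
{\it The weights.} If $x'=x\rho(t)\exp(\tau b)$ with $|b|\le 2R$, we write $b=b(x,x')$. This vector is unique for small $\tau$, and $b(x',x)=-\rho(t)b(x,x')$. In the coordinate $b$, the measure $\mu$ has density $(1+o(1))\nu$, for a constant $\nu$ depending only on $\tau$ and $t$. We put
$$w_t(y,y')=\frac{\gamma(b)}{\nu|Z_0|}\quad\text{if $b=b(f(y),f(y'))$ is defined and $|b|\le R$,}$$
and $w_t(y,y')=0$ otherwise. This function is symmetric and the first property is clear. The sum $\sum_{y'}w_t(y,y')$ is a Riemann sum, equal to $\int_{|b|\le R}\gamma+o(1)$. This gives the second property.

\medskip
{\it Closed cycles in $X$.} Fix $s$ and put $c=\rho(st)$. Let $h_i=\exp(\tau\beta_i)$ for $0\le i\le m-2$, and define $h_{m-1}$ by the equation
$$h_0\,c\,h_1\,c\cdots h_{m-1}\,c=1 .$$
Since $c^m=1$, equation~\eqref{e:closed} shows that the function $\tau^{-1}\log h_{m-1}$ converges to $\beta_{m-1}$ as $\tau\to0$, in the $C^1$ topology on bounded subsets of $\mathcal{B}$. Let $p_i$ be the density of $\tau^{-1}\log h_i$ for the Gaussian measure restricted to $\mathcal{E}$. We claim that for small $\tau$:
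\begin{equation}\label{e:dens}
p_0\ge\gamma/2\ \text{ on }\{|b|\le 3R/2\},\qquad p_i\le 2\gamma\cdot\mathbf{1}_{\{|b|\le 0.9R\}}\ \text{ for } i\ne0 .
\end{equation}
This is immediate for $i\neq m-1$. For $i=m-1$, complete $\beta_{m-1}$ to a linear coordinate system $(\beta_{m-1},\beta^\perp)$ on $\mathcal{B}$, with $\beta^\perp$ independent of $\beta_{m-1}$. On a ball containing $\mathcal{E}$, the map $(\tau^{-1}\log h_{m-1},\beta^\perp)$ is $C^1$-close to the identity. It therefore sends the restricted Gaussian measure to a measure whose density is at most twice the Gaussian one. Integrating in $\beta^\perp$ proves the claim.

Now choose $x_0\in X$ according to $\mu$, independently of $\beta$, and set
$$x_i'=x_i\rho(t)h_i,\qquad x_{i+1}=x_i'\rho(s).$$
The definition of $h_{m-1}$ gives $x_m=x_0$. Each $x_i$ has law $\mu$ and is independent of $\beta$. So on $\mathcal{E}$ the pair $(x_i,x_i')$ has density $(1+o(1))\,p_i(b(x_i,x_i'))/\nu$ with respect to $\mu\otimes\mu$.

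\medskip
{\it Rounding.} Independently for each $i$, choose $y_i'$ uniformly among the points of $Z_0$ in the cell of $x_i'$, and put $y_{i+1}=y_i's$. This is an $s$-cycle. Let $\mathbf{P}$ be its law, restricted to $\mathcal{E}$. The event $e_i=(y,y')$ means that $y'_{i-1}=ys$ and $y_i'=y'$. Its measure is thus $(1+o(1))/(\nu|Z_0|^2)$ times an average of $p_i(b(x\rho(s),x'))$, taken over $x$ in the cell of $ys$ and $x'$ in the cell of $y'$. All these vectors $b(x\rho(s),x')$ are within $o(1)$ of $b(f(y),f(y'))$. From~\eqref{e:dens} we get, for every pair $e$,
$$\mathbf{P}(e_0=e)\ge\frac{w_t(e)}{4|Z_0|},\qquad \mathbf{P}(e_i=e)\le\frac{4w_t(e)}{|Z_0|}\quad (i\neq0).$$
We define $P_{s,t}(\,\cdot\mid e)$ by conditioning $\mathbf{P}$ on $e_0=e$. The third property follows for $i\neq0$, and it is trivial for $i=0$.\hfill$\Box$

\section{Rips' relations and the proof of the theorem}\label{s:rips}

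Fix a finite presentation $Q=\langle A\mid\mathcal{R}\rangle$ with $A$ nonempty. The elements of $A^{\pm1}$ will be called {\it letters}, and we put $L=A^{\pm1}\cup\{1\}$. We are going to build a marked $\Lambda$-graph whose oriented edges carry {\it labels} in $L$, in addition to their colors. Opposite orientations will have inverse labels. Edges with label $1$ are called {\it horizontal}. The kernel of the homomorphism to $Q$ will be generated by horizontal loops.

In this section, {\it the constants implied by the notation $O(\cdot)$ depend only on $|A|$.}

\subsection*{The choice of $S$ and $T$}

Let $I$ be a set with $2|L|+1$ elements. Let $\mathcal{M}$ be the set of surjective maps $I\to L$ that take the value $1$ on more than half of $I$. We will need a large constant $C\ge 20|\mathcal{M}|$, depending only on $|A|$, which is determined in the proof of Proposition~\ref{p:task}. Choose an even integer $m>10C$ which exceeds the lengths of the relators, and a multiple $k$ of $|\mathcal{M}|$ with
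$$Cm\le k\le 2Cm .$$
Then~\eqref{e:angle} holds. Let $S$ be a set with $k$ elements, together with a map $s\mapsto\lambda_s\in\mathcal{M}$ whose fibers all have the same size.

The set of {\it types} is the $S$-set $\Theta=\{0,1\}^S\times I$, on which $s$ acts by changing the co\-or\-di\-nate of index $s$. The {\it parity} of $\theta=(v,i)$ is that of the sum of the coordinates of $v$. We label the edge from $\theta$ to $\theta s$ by
$$\ell(\theta,s)=\lambda_s(i)\ \text{ if $\theta$ is even},\qquad \ell(\theta,s)=\lambda_s(i)^{-1}\ \text{ if $\theta$ is odd}.$$
Thus $\ell(\theta s,s)=\ell(\theta,s)^{-1}$. The definition of $\mathcal{M}$ gives the following two properties.
\begin{itemize}
\item[(T1)] Fix a parity, generators $s,s'\in S$ and a label $a$. At least $|\Theta|/(2|I|)$ types of this parity satisfy $\ell(\theta,s)=a$, and at least $|\Theta|/(2|I|)$ satisfy $\ell(\theta,s)=\ell(\theta,s')=1$.
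\item[(T2)] If $\theta,\theta'$ have the same parity and $a\in L$, at least $k/|\mathcal{M}|$ generators $s$ satisfy $\ell(\theta,s)=\ell(\theta',s)=a$.
\end{itemize}

Let $\mathcal{U}\subset L^{m-1}$ consist of the sequences $(\xi,1,\dots,1,\xi^{-1})$, for all letters $\xi$, and of the relators, completed by $1$'s. We take for $T$ the set of all {\it tasks}, which are of two kinds. Each task comes with a set $\Phi$ of at most three types.
\begin{enumerate}
\item A task of the first kind is a triple $(\theta,s,s')$ with $s\neq s'$ and $\ell(\theta,s)=\ell(\theta,s')\neq1$. We put $\Phi=\{\theta,\theta s,\theta s'\}$.
\item A task of the second kind is a triple $(\theta,s,u)$ with $\ell(\theta,s)=1$ and $u\in\mathcal{U}$. We put $\Phi=\{\theta,\theta s\}$.
\end{enumerate}

The group $\Lambda$ and the integer $n$ are now determined, and they depend only on the presentation of $Q$. We choose $d(Q)$ so that the representation $\rho$ of Section~\ref{s:reflection} exists as soon as $\dim\g\ge d(Q)$. Given $\Gamma$, we take $\varepsilon$ from Proposition~\ref{p:marking}, and then $Z_0$, $f$ and the $w_t$ from Proposition~\ref{p:cycles}. Let $Z=Z_0\times\Theta$, with the diagonal action of $S$. Each point of $Z$ has a type, and the edges of $Z$ inherit the labels of $\Theta$.

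\subsection*{Carrying out one task}

\begin{prop}\label{p:task}
Let $t\in T$. For every large enough integer $D$ there is a $\Lambda$-graph $\Omega_t$ with labeled edges, using only the colors in $S\cup\{t\}$, with the following properties.
\begin{enumerate}
\item[(a)] The subgraph formed by the colors in $S$ is a $D$-sheeted covering of $Z$, and the covering map preserves colors and labels. The ends of each $t$-edge project to a pair of points of $Z_0$ on which $w_t$ is positive.
\item[(b)] The word of labels read around each polygon is trivial in $Q$.
\item[(c)] Let $e$ be a horizontal $t$-edge and $\xi$ a letter. Then $e$ lies on a polygon in which the two edges adjacent to $e$, oriented away from $e$, have label $\xi$, and all other edges are horizontal.
\item[(d)] Suppose $t=(\theta,s,s')$ is of the first kind, and let $\xi=\ell(\theta,s)$. Every vertex $\omega$ of type $\theta$ is the origin of a $t$-edge labeled $\xi$, which lies on two polygons, of colors $(s,t)$ and $(s',t)$. In both, the edges not containing $\omega$ are horizontal. All other $t$-edges are horizontal.
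\item[(e)] Suppose $t=(\theta,s,u)$ is of the second kind. Then all $t$-edges are horizontal. Every vertex $\omega$ of type $\theta$ lies on a polygon of colors $(s,t)$ whose $s$-edges, read from $\omega$ starting along the $t$-edge, have labels $u_1,\dots,u_{m-1},1$.
\end{enumerate}
\end{prop}
{\it Proof.} We first create a collection of abstract oriented $t$-edges, each lying over a pair of points of $Z$ of the same parity. We then group them into polygons. For $y=(z,\theta_1)$ and $y'=(z',\theta_2)$ we put
$$W(y,y')=w_t(z,z')/|\Theta| .$$
A type is called {\it clean} if it is at distance at least $2$ from $\Phi$ in the graph $\Theta$, and {\it remote} if it is at distance at least $3$. At most $3(1+k+k^2)\le|\Theta|/(4|I|)$ types fail to be remote. To {\it draw a type} will mean to choose it uniformly, and independently of earlier choices, among the remote types satisfying one of the conditions in (T1). Any given type is then drawn with probability $O(1/|\Theta|)$.

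\medskip
{\it Surrounding an edge.} Let $e$ be a $t$-edge over $(y,y')$, and let $s\in S$. Choose an $s$-cycle of $Z_0$ according to $P_{s,t}$, conditioned on the projection of $(y,y')$. We lift it to an $s$-cycle $(y_i,y_i')$ of $Z$ with $(y_0,y_0')=(y,y')$. The points $y_1=y's$ and $y'_{m-1}=ys$ are imposed. For $1\le i\le m-2$ we draw the type of $y_i'$, with the parity of $y_i$ and with a prescribed label on its $s$-edge. Unless stated otherwise this label is $1$. Since $m$ is even, $y_{m-1}$ and $y'_{m-1}$ also have the same parity. We call this operation {\it surrounding $e$ in color $s$}. To become a polygon, the resulting cycle needs a $t$-edge over each of the pairs $(y_i,y_i')$, $1\le i\le m-1$. We call these pairs its {\it requests} of color $s$.

\medskip
{\it Step 1: the stock.} Consider the pairs $(y,y')$ of the same parity, such that neither type belongs to $\Phi$ and at least one type is clean. Over each of them we create $\lfloor DW(y,y')/100\rfloor$ horizontal $t$-edges, called {\it stock edges}.

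\medskip
{\it Step 2: the task.} For each point $y=(z,\theta)$, where $\theta$ is the type appearing in $t$, we repeat the following $D$ times. Choose $z'$ with probability proportional to $w_t(z,z')$. Draw a type $\theta'$ with the parity of $\theta$, and create a new $t$-edge $e$ over $(y,(z',\theta'))$.
\begin{itemize}
\item If $t=(\theta,s,s')$, we require $\ell(\theta',s)=\ell(\theta',s')=1$. We give $e$ the label $\ell(\theta,s)$, and we surround it once in color $s$ and once in color $s'$.
\item If $t=(\theta,s,u)$, we require $\ell(\theta',s)=u_1$. We make $e$ horizontal, and we surround it in color $s$ with prescribed labels $u_2,\dots,u_{m-1}$.
\end{itemize}
The last request of each of these cycles ends at $ys$ or $ys'$, whose type is in $\Phi$. We meet it by creating a new horizontal edge. The other requests will be met from the stock.

After this step, every point of $Z$ with type in $\Phi$ lies under exactly $D$ ends of $t$-edges. No further edge will be created. Note that {\it every $t$-edge has an end of clean type}.

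\medskip
{\it Step 3: conjugating the horizontal edges.} Let $e$ be a horizontal $t$-edge over $(y,y')$, from Step 1 or from Step 2, and let $\xi$ be a letter. Choose $s$ uniformly among the generators whose label is $\xi$ at both $y$ and $y'$, and such that the types of $ys$ and $y's$ are not in $\Phi$. By (T2) there are at least $k/|\mathcal{M}|-6\ge k/(2|\mathcal{M}|)$ choices. Surround $e$ in color $s$. Different letters lead to different colors. If $e$ comes from Step 2, these colors also differ from the one used for $e$ there, because that one joins two types of $\Phi$.

\medskip
{\it The stock is sufficient.} All the requests still to be met are pairs of the kind considered in Step 1. Fix such a pair $(y,y')$ and a color $s$, and write $W=W(y,y')$. We bound the expected number of cycles of color $s$ that need a stock edge over $(y,y')$, counted with multiplicity.

We begin with the cycles of Step 2. The expected number of edges $e$ over a given pair $(z,z')$ of $Z_0$ is at most $2Dw_t(z,z')$. By Proposition~\ref{p:cycles}, for each $i$ the expected number of $i$-th requests of color $s$ over $(z,z')$ is at most $32Dw_t(z,z')$. For $1\le i\le m-2$ the types of the two ends of this request come from two different draws. So Step 2 contributes $O(mDW/|\Theta|)$. For $e$ itself and for the last request, one of the two types comes from a draw. Hence, counting the stock as well,
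\begin{equation}\label{e:number}
\text{the expected number of $t$-edges over any pair $(x,x')$ is $O(DW(x,x'))$.}
\end{equation}

We turn to Step 3, and fix a letter and an index $i$. An edge is surrounded in color $s$ with probability $O(1/k)$. Fix the types of its two ends. By~\eqref{e:number} and Proposition~\ref{p:cycles}, the expected number of resulting cycles whose $i$-th pair lies over the same pair of $Z_0$ as $(y,y')$ is $O(DW/k)$. It remains to sum over the types, taking into account that the $i$-th pair must also have the types of $y$ and $y'$.
\begin{itemize}
\item For $i=0$, the types of both ends are determined.
\item For $i=1$ or $m-1$, the type of one end is determined. There are $|\Theta|$ choices for the other, and one draw must take a given value, which has probability $O(1/|\Theta|)$.
\item For the other indices there are $|\Theta|^2$ choices, and two draws must take given values, which has probability $O(1/|\Theta|^2)$.
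\end{itemize}
In all cases the sum is $O(DW/k)$.

Summing over the letters and the indices, and using $|\Theta|\ge k$, we find a total of $O(mDW/k)$. Since $k\ge Cm$, we can fix $C$ in terms of $|A|$ so that this is at most $DW/200$.

Next, consider a point of $Z$ whose type is not in $\Phi$. It lies under at most $D/25$ ends of stock edges. Each edge of Step 2 has an end with type in $\Phi$, so by~\eqref{e:number} the expected number of ends of such edges over our point is $O(D/|\Theta|)$. If $C$ is large, the expected total is at most $D/4$.

Each of these finitely many counts is a sum of $O(D)$ independent random variables, bounded independently of $D$. (Here the number of summands may depend on $Z$, which is fixed.) The first count vanishes identically when $W=0$. By the law of large numbers, for every large $D$ there is an outcome such that:
\begin{itemize}
\item for each pair and each color, there are enough stock edges for all the cycles that need one;
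\item each point whose type is not in $\Phi$ lies under at most $D/2$ ends of $t$-edges.
\end{itemize}
We fix such an outcome. We then assign stock edges to the requests, in such a way that each $t$-edge is used at most once in each color.

\medskip
{\it The graph.} The vertices of $\Omega_t$ are the ends of the $t$-edges, together with enough additional {\it free} vertices to have exactly $D$ vertices over each point of $Z$. Each cycle of color $s$ is made into a polygon by joining the ends of its consecutive $t$-edges by $s$-edges. For each edge $\{y,ys\}$ of $Z$, this gives a partial bijection between the fibers over $y$ and $ys$, which we extend to a bijection. When neither $y$ nor $ys$ has its type in $\Phi$, at least half of each fiber is free. In that case we choose the extension so that each remaining end of a $t$-edge is joined to a free vertex.

Consider a component of the subgraph of colors $s$ and $t$ which is not one of our polygons. Each of its $t$-edges has a clean end. This end is joined by an $s$-edge to a free vertex, at which the component stops. So the component is a path with at most two $t$-edges, and its length is at most $5<m$. Thus $\Omega_t$ is a $\Lambda$-graph. Properties (a), (c), (d) and (e) hold by construction. The word read around a polygon is $\xi\xi^{-1}$ or a relator, which gives (b).\hfill$\Box$

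\subsection*{Carrying out all tasks at once}

We choose the same $D$ for all $t$, and we let $\pi_t:\Omega_t\to Z$ be the projections. To combine the $\Omega_t$ we use a form of the retraction argument familiar from the theory of special cube complexes~\cite{hw}.

Let $H$ be the finite group of permutations of $\bigsqcup_t\Omega_t$ generated by $S$. It also acts on $Z$. Make $\Omega_t\times H$ into a graph by setting
$$(\omega,h)s=(\omega s,hs),\qquad (\omega,h)t=(\omega t,h).$$
This is a covering of $\Omega_t$. Polygons lift to polygons, because $m$ is even. Choose maps $j_t:\Omega_t\to\{1,\dots,D\}$ which are bijective on each fiber of $\pi_t$. Let $\Omega=Z\times\{1,\dots,D\}\times H$, with $(y,j,h)s=(ys,j,hs)$. The map
$$\Omega_t\times H\to\Omega,\qquad (\omega,h)\mapsto\big(\pi_t(\omega),\,j_t(\omega h^{-1}),\,h\big)$$
is a bijection which commutes with $S$ and with the projections to $Z$. We use it to transport the $t$-edges and their labels to $\Omega$.

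Doing this for every $t$ makes $\Omega$ a labeled $\Lambda$-graph. Its subgraph of colors $S\cup\{t\}$ covers $\Omega_t$, so properties (b) to (e) hold in $\Omega$ for all $t$. By (a), the composition $\Omega\to Z\to Z_0\to X$ is an $\varepsilon$-marking. We replace $\Omega$ by one of its components and put $\Delta=\pi_1(K(\Omega),\omega_0)$. By Propositions~\ref{p:graph} and~\ref{p:marking}, $\Delta$ is word-hyperbolic, $K(\Omega)$ is aspherical, and $\Delta$ embeds in $\Gamma$ as an undistorted subgroup. By (b), reading labels defines a homomorphism $\phi:\Delta\to Q$. The following proposition completes the proof of the main theorem.

\begin{prop}
The image of $\phi$ has finite index in $Q$, and its kernel is finitely generated.
\end{prop}
{\it Proof.} By an $S$-edge we mean an edge whose color is in $S$. By (T2), every vertex is the origin of $S$-edges with all possible labels. So every word in $A^{\pm1}$ can be read along a path starting at $\omega_0$. Two such paths with the same endpoint give the same coset of $\phi(\Delta)$, which therefore has finite index.

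Let $\mathcal{N}$ be the set of homotopy classes, relative to endpoints, of horizontal edge paths in $K(\Omega)$. Fix a letter $\xi$. If $\sigma,\sigma'$ are two $S$-edges labeled $\xi$ with the same origin, then
\begin{equation}\label{e:link}
\sigma^{-1}\sigma'\in\mathcal{N}.
\end{equation}
Indeed, suppose they are distinct, and apply (d) to the corresponding task of the first kind. It provides a $t$-edge $e$ with $\sigma^{-1}e\in\mathcal{N}$ and $\sigma'^{-1}e\in\mathcal{N}$.

Say that $\eta\in\mathcal{N}$ is {\it $\xi$-stable} if $\sigma^{-1}\eta\,\sigma'\in\mathcal{N}$, where $\sigma$ and $\sigma'$ are $S$-edges labeled $\xi$ starting at the origin and at the end of $\eta$. By~\eqref{e:link} this does not depend on the choice of $\sigma$ and $\sigma'$. Hence products and inverses of $\xi$-stable classes are $\xi$-stable. Horizontal $t$-edges are $\xi$-stable by (c). Let $\sigma$ be a horizontal $S$-edge, of color $s$, at a vertex of type $\theta$. Apply (e) to the task $(\theta,s,(\xi,1,\dots,1,\xi^{-1}))$. It provides two horizontal $t$-edges $e,e'$ such that $e'\sigma e$ is $\xi$-stable. So $\sigma$ is $\xi$-stable too. Thus every element of $\mathcal{N}$ is $\xi$-stable, for every letter $\xi$.

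Consider now a path whose word of labels is trivial in the free group on $A$. We claim that its class lies in $\mathcal{N}$. By (d), each nonhorizontal $t$-edge can be replaced, up to homotopy, by an $S$-edge with the same label and a horizontal path. If the path is then not horizontal, two consecutive letters of its word cancel. So it has a subpath $\sigma^{-1}\eta\,\sigma'$ as above, which we replace by a horizontal path. The claim follows by induction on the number of letters.

Finally, let $\alpha$ be a loop at $\omega_0$ in the kernel of $\phi$. In the free group, its word is a product of conjugates of relators and of their inverses. By (T2) and (e), every relator is read around a polygon at every vertex. Since every word can be read from $\omega_0$, there is a null-homotopic loop $\alpha'$ at $\omega_0$ whose word equals that of $\alpha$ in the free group. By the claim, $\alpha\alpha'^{-1}$ lies in $\mathcal{N}$, and so does $\alpha$. The kernel of $\phi$ is therefore the image of the fundamental group, based at $\omega_0$, of the finite graph formed by the horizontal edges.\hfill$\Box$

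\medskip
{\it Proof of the corollary.} By Higman's theorem~\cite{higman}, there is a finitely presented group $Q$ containing every finitely generated recursively presented group. Take $d=d(Q)$. Let $\Delta<\Gamma$ be a Rips subgroup over $Q$, with kernel $N$ and image $Q_1<Q$.

The group $Q_1$ still contains every such group $P$. To see this, choose a normal subgroup $Q_2$ of $Q$, of finite index $j$, contained in $Q_1$. Embed a direct power $P^r$ into $Q$. If $r$ is large, $j$ of the factors induce the same homomorphism $P\to Q/Q_2$. The diagonal copy of $P$ in the product of these $j$ factors then lies in $Q_2$.

Since $N$ is finitely generated, so is the inverse image in $\Delta$ of any finitely generated subgroup of $Q_1$. This proves the first point. If $P<Q_1$ is finitely generated but not finitely presented, so is its inverse image. In the same way, two finitely generated subgroups of $Q_1$ whose intersection is not finitely generated lift to such a pair in $\Delta$. This proves the second point.

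The finitely presented group $Q_1$ has unsolvable word problem, so membership in $N$ is undecidable. As $\Gamma$ has solvable word problem, a computable bound on the distortion of $N$ would allow one to decide membership in $N$. Lastly, $N$ is not separable because $Q_1$ is not residually finite.\hfill$\Box$

\medskip
We end with a comment on the hypotheses. Simplicity of $G$ was used only to produce a representation of ${\rm Isom}(\HH^n)$ satisfying~\eqref{e:eigen}. The theorem therefore holds as well for cocompact lattices in a connected semisimple group with trivial center having one noncompact simple factor of dimension at least $d(Q)$. Some lower bound on the dimension is necessary, since Kleinian groups are coherent. It would be interesting to know whether the corollary already holds for lattices in ${\rm PO}(4,1)$ and ${\rm PU}(2,1)$, and for the fillings studied in~\cite{py}.

\end{document}
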